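\documentclass[oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\wa}{\mathsf{a}}
\newcommand{\wb}{\mathsf{b}}
\newcommand{\wc}{\mathsf{c}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\rate}{\mathfrak{c}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{The Rate of Decay of the Emptiness Formation Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

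\begin{document}
\maketitle

\begin{abstract}
We determine the exact Gaussian rate of decay of the emptiness formation probability in the ground state of the spin-$1/2$ XXZ chain, for every anisotropy $\Delta<1$. In the critical regime it is the rate predicted in 2002 by Korepin, Lukyanov, Nishiyama and Shiroishi and by Kitanine, Maillet, Slavnov and Terras. In every dimension $d$ we prove upper and lower bounds of the form $\exp(-cL^d\min(L,\beta))$ for all $\Delta<1$ and $\beta\ge1$. This removes the restrictions on $\Delta$ in the theorem of Crawford, Ng and Starr. The main tools are an exponential tilt of the Gibbs state, a maximum principle in the spectral parameter, and an estimate on overlaps of Bethe vectors of an open chain.
\end{abstract}

\section{Introduction and Main Results.}

The emptiness formation probability is the probability that all the spins in a box of side $L$ point up. In the ground state of the $d$-dimensional XXZ model it should decay like $\exp(-cL^{d+1})$ whenever the anisotropy $\Delta$ is less than $1$. For $d=1$ there is also a prediction for the value of $c$.

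Crawford, Ng and Starr \cite{CNS} proved a lower bound of this order for $-1\le\Delta<1$ and an upper bound for $\Delta\le0$. For the ground state of the chain they covered all $\Delta<1$, with unspecified constants. We prove both bounds for all $\Delta<1$ in every dimension, and for $d=1$ we identify the constant.

\subsection{Set-up}

Let $\T_N$ be the $d$-dimensional discrete torus of even side $N$, and let $\B_L\subset\T_N$ be a box of side $L$. Each site carries a spin $\frac12$, and $S^\pm=S^x\pm iS^y$. The Hamiltonian is
\[
H_N=\sum_{\{\bi,\bj\}}h_{\bi\bj},\qquad h_{\bi\bj}=-\big(S^x_\bi S^x_\bj+S^y_\bi S^y_\bj+\Delta S^z_\bi S^z_\bj\big),
\]
where the sum is over edges. For a set of sites $B$, the operator $H_B$ is the sum over the edges inside $B$. The Gibbs state is $\langle\cdot\rangle_{N,\Delta,\beta}$, and $\beta=\infty$ means the limit $\beta\to\infty$.

We write $\Psi(\eta)$ for the basis vector of a spin configuration $\eta$. The relation $A\succeq A'$ means entrywise inequality in this basis. Constants $c,C>0$ depend only on $d$ and $\Delta$, and may change from line to line.

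\subsection{Emptiness Formation Probability}

The quantity of interest is the expectation of $\Q_L=\prod_{\bi\in\B_L}(\frac12+S^z_\bi)$.

\begin{theorem}\label{thm:d}
Let $d\ge1$, $L^d\le N^d/2$ and $0\le\beta\le\infty$. For every $\Delta\in\R$,
\begin{equation}\label{eq:Ld}
\langle\Q_L\rangle_{N,\Delta,\beta}\ge\exp\big(-CL^d(1+\min(L,\beta))\big),
\end{equation}
and for every $\Delta<1$,
\begin{equation}\label{eq:Ud}
\langle\Q_L\rangle_{N,\Delta,\beta}\le\exp\big(-cL^d\min(L,\beta)\big).
\end{equation}
\end{theorem}

The range $\Delta<1$ is optimal. At $\beta=\infty$ the expectation is $1/(L^d+1)$ for $\Delta=1$ and $\frac12$ for $\Delta>1$. We prove \eqref{eq:Ld} in \S\ref{S:Ld} and \eqref{eq:Ud} in \S\ref{S:Ud}.

Now let $d=1$ and $\Delta<1$. Write $\Delta=-\cos\zeta$. Here $\zeta\in[0,\pi)$ in the \emph{critical} case $-1\le\Delta<1$, and $\zeta=i\gamma$ with $\gamma>0$ in the \emph{massive} case $\Delta<-1$. Define
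\begin{equation}\label{eq:rate}
s(x)=\frac{\sinh\zeta x}{\zeta},\qquad
\rate(\Delta)=\frac14\int_\R\log\left|\frac{s(x+i)}{s(x)}\right|\frac{dx}{\cosh(\pi x/2)},
\end{equation}
with $s(x)=x$ if $\zeta=0$. Let $P_N(L)=\langle\Q_L\rangle_{N,\Delta,\infty}$.

\begin{theorem}\label{thm:1}
Let $d=1$ and $\Delta<1$. For every $L$,
\begin{equation}\label{eq:U1}
\limsup_{N\to\infty}P_N(L)\le e^{-\rate(\Delta)L(L-1)}.
\end{equation}
As $L\to\infty$, uniformly in $N\ge L^{1.1}$,
\begin{equation}\label{eq:L1}
P_N(L)\ge e^{-\rate(\Delta)L^2-o(L^2)}.
\end{equation}
Hence in the thermodynamic limit the emptiness formation probability is $e^{-\rate(\Delta)L^2+o(L^2)}$.
\end{theorem}

We prove \eqref{eq:U1} in \S\ref{S:U1} and \eqref{eq:L1} in \S\ref{S:L1}. A Fourier transform (see the Appendix) gives
\begin{equation}\label{eq:rate2}
\rate=\int_0^\infty\frac{\sinh((\pi-\zeta)t)\sinh(\zeta t)}{\sinh(\pi t)\cosh(2\zeta t)}\,\frac{dt}{t}\quad(|\Delta|<1),\qquad
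\rate=\frac\gamma2+\sum_{k\ge1}\frac{e^{-k\gamma}\sinh k\gamma}{k\cosh2k\gamma}\quad(\Delta<-1).
\end{equation}
For the isotropic antiferromagnet, $e^{\rate(-1)}=\Gamma(\frac14)^2/(\pi\sqrt{2\pi})=1.66925\ldots$.

\subsection{Background and Motivation}

Korepin, Lukyanov, Nishiyama and Shiroishi \cite{KLNS} conjectured that in the critical case the emptiness formation probability is asymptotic to $AL^{-\alpha}e^{-\rate L^2}$, with $\rate$ as above and an explicit $\alpha$. (Their $\Delta$ has the opposite sign.) Kitanine, Maillet, Slavnov and Terras obtained the same $\rate$ from a saddle point approximation to a multiple integral \cite{KMST}, and applied that method to the massive case as well \cite{KMSTrev}. The approximation discards a determinant that has not been controlled. To our knowledge the rate had been established only at $\Delta=0$ \cite{STN} and $\Delta=-\frac12$ \cite{KMST0}, where there are closed formulas. For the hydrodynamic approach and the assumptions on which it rests, see \cite{AK}.

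Theorem \ref{thm:1} proves the leading term of the conjecture. We do not obtain the prefactor $AL^{-\alpha}$, and for $d\ge2$ we do not prove that a limiting rate exists.

Several of our ideas have earlier sources. The proof of \eqref{eq:Ud} combines an estimate of Agmon type \cite{Agmon} with H\"older's inequality in imaginary time, which is also used in \cite{CNS}. The proof of \eqref{eq:U1} turns the inversion relation method \cite{Stroganov,Baxter} into an inequality. It is motivated by the difference equations for correlation functions \cite{JM,BJMST}. Lemma \ref{lem:inv} rests on fusion \cite{KRS}, and a related estimate in the Hilbert--Schmidt norm underlies \cite{IMP}. In the proof of \eqref{eq:L1}, the density $\sigma$ and the functional $\mathcal S$ are those of the saddle point computation in \cite{KMST}. Kozlowski \cite{KozOpen} carried out the corresponding computation for an open chain.

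\section{The Lower Bound \eqref{eq:Ld} in Theorem \ref{thm:d}.}\label{S:Ld}

We disconnect a slightly larger box from the rest of the system for a time of order $L$. During that time we bring its up spins into $\B_L$ and return them.

\begin{lemma}\label{lem:comp}
Let $H$ be a sum of terms $h_{\bi\bj}$ and a diagonal operator. Let $H'$ be obtained by deleting at most $k$ of these terms and adding a diagonal operator of norm at most $k$. Then
\[
e^{-tH}\succeq e^{-Ckt}e^{-tH'}\succeq0\qquad(t\ge0).
\]
If $\eta'$ is obtained from $\eta$ by $k$ successive exchanges of spins across edges of $B$, then
\[
\langle\Psi(\eta'),e^{-H_B}\Psi(\eta)\rangle\ge e^{-C|B|}\,2^{-k}/k!.
\]
If these edges are disjoint, the left side is at least $e^{-C|B|}$.
\end{lemma}

\begin{proof}
We have $C-h_{\bi\bj}\succeq0$, and the entry for an exchange is $\frac12$. Expand the exponential in powers of these operators. For the last claim, first delete all the other edges.
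\end{proof}

\begin{proof}[Proof of \eqref{eq:Ld}]
It suffices to treat $\beta<\infty$. Let $B\supset\B_L$ be a box of side $L'=\min(2L,N)$, so that $|B|\ge2L^d$. Let $H'$ be the sum over the edges that do not touch $B$. Then $\|H_N-H'\|\le CL^d$. Put $\tau=(2d-1)L'$.

If $\beta<2\tau$, Lemma \ref{lem:comp} gives
\[
\tr(\Q_Le^{-\beta H_N})\ge e^{-C\beta L^d}2^{-L^d}\tr e^{-\beta H'}\ge e^{-C(1+\beta)L^d}\tr e^{-\beta H_N},
\]
which is \eqref{eq:Ld}.

Suppose that $\beta\ge2\tau$. Let $\mathbf P$ project onto the configurations with at least $|B|/2$ up spins in $B$. Every permutation of $B$ is a product of $\tau$ rounds of exchanges across disjoint edges \cite{ACG}. So $\tau$ rounds take any configuration in the range of $\mathbf P$ to one in the range of $\Q_L$. By Lemma \ref{lem:comp},
\[
e^{-\tau H_N}\Q_Le^{-\tau H_N}\succeq e^{-C\tau L^d}\,\mathbf Pe^{-2\tau H'}.
\]
Multiply by $e^{-(\beta-2\tau)H_N}$ and take the trace. Spin flip symmetry and the Golden--Thompson inequality give
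\[
\tr(\Q_Le^{-\beta H_N})\ge\tfrac12e^{-C\tau L^d}\tr\big(e^{-2\tau H'}e^{-(\beta-2\tau)H_N}\big)\ge e^{-C\tau L^d}\tr e^{-\beta H_N}.\qedhere
\]
\end{proof}

\section{The Upper Bound \eqref{eq:Ud} in Theorem \ref{thm:d}}\label{S:Ud}

We bound an exponential moment of a smoothed magnetization. The tilt acts like a weak magnetic field applied for a time $\min(L,\beta)$, and a weak field cannot saturate the spins. Reflection positivity is not needed.

Assume $0<\beta<\infty$ and put
\[
V=\epsilon\sum_\bi g(\bi)S^z_\bi,\qquad g(\bi)=L^{-1}\operatorname{dist}(\bi,\T_N\setminus\B_L),\qquad\tau=\min(L,\beta).
\]
Let $\langle\cdot\rangle'$ be the Gibbs state of $H_N-V$ at inverse temperature $\beta$.

\begin{lemma}\label{lem:sat}
Let $\Delta<1$. There are $c,\epsilon_0,L_0>0$ such that $\|V\|-\langle V\rangle'\ge c\epsilon L^d$ whenever $0<\epsilon\le\epsilon_0$ and $L\ge L_0$.
\end{lemma}

\begin{proof}
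Let $B$ be a cube of side $k$, and let $\Q_B$ project onto all spins up in $B$. Let $U$ rotate the spins of $B$ from the $z$ direction to the $x$ direction. Put $D=U^*(H_N-V)U-(H_N-V)$. A unitary cannot lower the energy of a Gibbs state, so $\langle D\rangle'\ge0$.

On the range of $\Q_B$, the rotation lowers the energy of each edge inside $B$ by $(1-\Delta)/4$. Hence
\[
\Q_BD\Q_B\le\big(-\tfrac14(1-\Delta)k^d+Ck^{d-1}+\epsilon k^d\big)\Q_B\le-\Q_B
\]
for a suitable fixed $k$ and all small $\epsilon$. Therefore
\[
0\le-\langle\Q_B\rangle'+3\|D\|\sqrt{\langle1-\Q_B\rangle'}.
\]
Since $\|D\|\le Ck^d$, we get $\sum_{\bi\in B}\langle\frac12-S^z_\bi\rangle'\ge\langle1-\Q_B\rangle'\ge c$. Sum this over $cL^d$ disjoint cubes on which $g\ge\frac14$.
\end{proof}

\begin{lemma}\label{lem:tilt}
For $0<\epsilon\le1$ we have $\langle e^{\tau V}\rangle_{N,\Delta,\beta}\le\exp\big(\tau\langle V\rangle'+C\tau\epsilon^2L^d\big)$.
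\end{lemma}

\begin{proof}
For $0\le t\le\tau$ let $H(t)=e^{tV}H_Ne^{-tV}$. Conjugation multiplies $S^+_\bi S^-_\bj$ by $e^{t\epsilon(g(\bi)-g(\bj))}$. The exponent is at most $\epsilon$ in absolute value, and it vanishes on all but $CL^d$ edges. So the Hermitian part satisfies $\|\Re H(t)-H_N\|\le C\epsilon^2L^d$.

The operator $U(t)=e^{tV}e^{-tH_N}$ solves $U'=(V-H(t))U$. By the Trotter formula, $U(\tau)$ is a limit of products of $k$ factors $e^{(\tau/k)(V-\Re H(t_j))}$, separated by unitaries. Apply H\"older's inequality for traces to $\tr(U(\tau)e^{-(\beta-\tau)H_N})$. Use the exponent $k\beta/\tau$ for each of the $k$ factors and $\beta/(\beta-\tau)$ for the last one. This gives
\[
\langle e^{\tau V}\rangle_{N,\Delta,\beta}\le e^{C\tau\epsilon^2L^d}\left(\frac{\tr e^{-\beta(H_N-V)}}{\tr e^{-\beta H_N}}\right)^{\tau/\beta}.
\]
By convexity of the pressure, the ratio is at most $e^{\beta\langle V\rangle'}$.
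\end{proof}

\begin{proof}[Proof of \eqref{eq:Ud}]
We have $\Q_L\le e^{\tau(V-\|V\|)}$. For $L\ge L_0$ the two lemmas give the bound $\exp(-(c\epsilon-C\epsilon^2)\tau L^d)$, and we fix $\epsilon$ small. For $L<L_0$ we use $\langle\Q_L\rangle_{N,\Delta,\beta}\le\frac12$.
\end{proof}

\section{One dimensional results using the six vertex model}\label{S:6v}

From now on $d=1$ and $\Delta<1$. The ground state $\psi_N$ of $H_N$ is unique and has magnetization zero \cite{YY,AL}. We normalize it and take its entries nonnegative. It is translation invariant.

\subsection{The transfer matrix}

For complex $x$ let $\wa=s(i-x)$, $\wb=s(x)$ and $\wc=s(i)$. Define a $2\times2$ matrix of one-site operators by
\[
\LL_{++}=\diag(\wa,\wb),\quad\LL_{--}=\diag(\wb,\wa),\quad\LL_{+-}=\wc S^-,\quad\LL_{-+}=\wc S^+ .
\]
Let $T(x)=\LL^{(N)}\cdots\LL^{(1)}$. The entry $T_{\alpha\epsilon}$ describes a row of $N$ vertices. The horizontal spin enters at site $1$ with the value $\epsilon$ and leaves at site $N$ with the value $\alpha$.

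The transfer matrix $t=T_{++}+T_{--}$ commutes with $H_N$ \cite{Sutherland,Baxter}, so $t(x)\psi_N=\Lambda_N(x)\psi_N$. For $x=iu$ with $0<u<1$, the three weights are $i$ times positive numbers. Then $|\Lambda_N(iu)|$ is the Perron--Frobenius eigenvalue in the sector of magnetization zero.

Let $x$ be real. Then $\wb$ is real, $\wc$ is imaginary and $|\wa|^2=\wb^2-\wc^2$. Hence $T(x)/|\wa|^N$ is unitary. Also $\LL_{\alpha\epsilon}(x+i)=-\LL_{-\alpha,-\epsilon}(x)^*$. It follows that
\begin{equation}\label{eq:norm}
\|T_{\alpha\epsilon}(x)\|,\ \|T_{\alpha\epsilon}(x+i)\|\le|s(x+i)|^N,\qquad\Lambda_N(x+i)=\overline{\Lambda_N(x)}\qquad(x\in\R).
\end{equation}
The norm bounds also hold for rows of odd length.

\subsection{An inversion relation}

The next lemma says that a long row forgets the spin which entered it.

\begin{lemma}\label{lem:inv}
Let $x\in\R$ and let $Y$ be a traceless $2\times2$ matrix. For all $\alpha,\alpha'$,
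\[
|\wa|^{-2N}\Big\|\sum_{\epsilon,\epsilon'}Y_{\epsilon\epsilon'}T_{\alpha\epsilon}(x)^*T_{\alpha'\epsilon'}(x)\Big\|\longrightarrow0
\]
as $N\to\infty$ through all integers.
\end{lemma}

\begin{proof}
For complex $x$ put $\wa^\dagger=-s(x+i)$ and
\[
(\Phi(x)Y)_{\alpha\alpha'}=\frac1{\wa\wa^\dagger}\sum_{\epsilon,\epsilon'}Y_{\epsilon\epsilon'}\LL_{\alpha\epsilon}(\bar x)^*\LL_{\alpha'\epsilon'}(x).
\]
We must bound the entries of $\Phi^{(N)}\cdots\Phi^{(1)}Y$. The traceless matrices are spanned by the matrix units $e_{+-},e_{-+}$ and by $e_0=e_{++}-e_{--}$. Direct multiplication shows that $\Phi$ preserves them, and that $\Phi=\wb\mathcal L/(\wa\wa^\dagger)$ on them, where
\[
\mathcal L(e_{+-}\otimes{\downarrow})=\wa\,e_{+-}\otimes{\downarrow},\qquad
\mathcal L=\begin{pmatrix}\wa^\dagger&2\Delta\wc\\\wc&\wb\end{pmatrix}\ \text{ on }\ (e_{+-}\otimes{\uparrow},\ e_0\otimes{\downarrow}).
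\]
The remaining entries are given by spin flip. The determinant of this block is $\wa\,s(x+2i)$.

If $\Delta=0$, then $\Phi$ is block triangular, and for real $x$ its diagonal blocks have norm at most $|\wb/\wa|<1$. The claim follows.

If $\Delta\ne0$, declare $e_{+-}$, $e_{-+}$ and $e_0/\sqrt{2|\Delta|}$ to be orthonormal. For $\Delta<0$ put $h=\frac12$ and consider the line $\Im x=-h$. For $\Delta>0$ put $h=\frac12(\pi/\zeta-1)$ and consider the line $\Im x=h$. On this line
\[
\wa^\dagger=\operatorname{sgn}(\Delta)\,\bar\wb,\qquad|s(x+2i)|=|\wa|.
\]
So the columns of the block are orthogonal and have length $|\wa|$. Thus $\Phi$ is unitary there, and the entries of $\Phi^{(N)}\cdots\Phi^{(1)}Y$ have norm at most $C\|Y\|$. Taking adjoints gives the same bound on the conjugate line.

In the strip $|\Im x|\le h$ these entries are analytic and bounded, and they vanish to order $N$ at $x=0$. By the Schwarz lemma their norm is at most $C\|Y\|\,|\tanh(\pi x/4h)|^N$.
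\end{proof}

\subsection{The largest eigenvalue}

Let $\Sigma=\{0\le\Im x\le1\}$. Let $\kappa$ be the zero-free analytic function on $\Sigma$ such that $\kappa(i/2)\in i\R_+$ and $\log|\kappa|$ is the Poisson integral of $\log|s(\Re x+i)|$ on both boundary lines. By symmetry, $\kappa(iu)\in i\R_+$ for $0\le u\le1$.

At $x=i/2$ the weights satisfy $\wa=\wb$. Lieb's formula for the six vertex model \cite{Lieb} states that the free energy per site at this point is $\log|\kappa(i/2)|$. A proof for all $\Delta<1$ is in \cite[Theorem 1]{DKKMT}, where the Poisson integral is written as a Fourier integral or series.

\begin{proposition}\label{prop:B}
The functions $B_N=\Lambda_N/\kappa^N$ converge to $1$ in $L^2(\partial\Sigma)$ with respect to harmonic measure from $i/2$. Hence they converge to $1$ at every interior point.
\end{proposition}

\begin{proof}
By \eqref{eq:norm} and the Phragm\'en--Lindel\"of principle, $|B_N|\le2$ on $\Sigma$. For real $x$,
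\[
t^*t=\big(T_{+-}^*T_{+-}+T_{--}^*T_{--}\big)+\big(T_{++}^*T_{++}-T_{+-}^*T_{+-}\big)+T_{++}^*T_{--}+T_{--}^*T_{++}.
\]
The first bracket equals $|\wa|^{2N}$, and Lemma \ref{lem:inv} applies to the rest. So $|B_N|\to1$ pointwise on $\partial\Sigma$. We have
\[
\int|B_N-1|^2=\int|B_N|^2-2B_N(i/2)+1,
\]
so it suffices to show that $B_N(i/2)\ge1$.

Take the positive weights $|\wa|=|\wb|$ and $|\wc|$ on an $N\times N'$ torus, with $N'$ even. Cut it along two opposite columns of horizontal edges, carrying configurations $\eta$ and $\eta'$. Let $Z_k(\eta,\eta')$ be the partition function of one half, given that the vertical spins in its first row have sum $k$. Reflecting one half onto the other and flipping the vertical spins preserves the weights. So the partition function at magnetization zero is
\[
\sum_{\eta,\eta',k}Z_k(\eta,\eta')^2\ge\frac1{N+1}\sum_{\eta,\eta'}\Big(\sum_kZ_k(\eta,\eta')\Big)^2\ge\frac{\lambda_{N'}^N}{N+1}.
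\]
Here $\lambda_{N'}$ is the largest eigenvalue of the column transfer matrix, which is symmetric. Take $N'$-th roots and let $N'\to\infty$. This gives $|\Lambda_N(i/2)|\ge|\kappa(i/2)|^N$.
\end{proof}

\section{The Upper Bound \eqref{eq:U1} in Theorem \ref{thm:1}}\label{S:U1}

We realize the probability for $m+1$ sites as the value at $0$ of an analytic function on $|\Im x|<1$. On the boundary of this strip, unitarity bounds the function in terms of the probability for $m$ sites.

Fix $m$. Let $\Pi$ project onto the last $m$ spins being up, and define
\[
F_N(x)=\kappa(x)^{-N}\langle\psi_N,\Pi\,T_{++}(x)\psi_N\rangle,\qquad x\in\Sigma.
\]
Let $\widetilde T$ be the row formed by the first $N-m$ sites. If both outgoing spins at a vertex are up, so are both incoming spins. Therefore
\begin{equation}\label{eq:forced}
\Pi\,T_{++}=\wa^m\,\Pi\,\widetilde T_{++}\Pi.
\end{equation}
With \eqref{eq:norm}, this gives for real $x$
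\begin{equation}\label{eq:bdry}
|F_N(x)|\le P_N(m),\qquad|F_N(x+i)|\le\left|\frac{s(x)}{s(x+i)}\right|^mP_N(m).
\end{equation}
In particular $|F_N|\le1$ on $\Sigma$. Any sequence of values of $N$ has a subsequence along which, for every $m$, both $P_N(m)\to P(m)$ and $F_N\to F$. The latter holds in the interior and in the weak-$*$ sense on $\partial\Sigma$.

\begin{lemma}\label{lem:refl}
The function $F$ extends analytically to $|\Im x|<1$, with $F(\bar x)=\overline{F(x)}$ and $F(0)=P(m+1)$.
\end{lemma}

\begin{proof}
For real $x$,
\[
\overline{B_N}F_N=|\wa|^{-2N}\big(\langle T_{++}\psi_N,\Pi T_{++}\psi_N\rangle+\langle T_{--}\psi_N,\Pi T_{++}\psi_N\rangle\big).
\]
The first term is real. By \eqref{eq:forced}, the second involves the first $N-m$ sites only through the operators $\widetilde T_{\alpha-}^*\widetilde T_{++}$. So it contributes $o(1)$, by Lemma \ref{lem:inv}. By Proposition \ref{prop:B}, the boundary values of $F$ on $\R$ are real, and the reflection principle applies.

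Now let $x=iu$ with $u>0$ small. Weight a configuration of one periodic row by its vertex weights, times the entries of $\psi_N$ at its incoming and outgoing spins. After normalization this is a translation invariant probability measure, and the outgoing spins have law $\psi_N^2$. The ratio $F_N(iu)/B_N(iu)$ is the probability that the last $m$ outgoing spins, and the horizontal spin entering site $1$, are all up.

That horizontal spin equals the outgoing spin at site $1$ unless the vertex there has type $\wb$. Let $q$ be the probability of this type. Replacing $|\wb|$ by $1$ multiplies the total weight by at most $C^N$. Jensen's inequality then gives $|\wb|^{-Nq}\le C^N$, so $q\le C/\log(1/u)$. Hence $|F(iu)-P(m+1)|\le C/\log(1/u)$, and we let $u\to0$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:U1}]
In the strip $|\Im x|<1$, harmonic measure from $0$ has density $1/(4\cosh(\pi x/2))$ on each boundary line. The function $\log|F|$ is subharmonic and bounded above. So \eqref{eq:bdry}, Lemma \ref{lem:refl} and \eqref{eq:rate} give
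\[
P(m+1)\le e^{-2m\rate}P(m).
\]
Multiply these inequalities for $1\le m<L$.
\end{proof}

\section{The Lower Bound \eqref{eq:L1} in Theorem \ref{thm:1}}\label{S:L1}

We first reduce the problem to an open chain with a block of $m$ up spins at one end. There we test a Bethe eigenvector against the Bethe vector obtained by removing $m$ of its roots. The chain is only slightly longer than the block. Factors $e^{O(n\log n)}$ in its length $n$ are therefore harmless, and norms can be bounded crudely. We never need to know that the eigenvector is the ground state.

Let $m\to\infty$, and put
\[
n=\lfloor m^{1.01}\rfloor,\qquad M=\lfloor\tfrac n2-n^{2/3}\rfloor,\qquad r=\tfrac{n+1}2-M.
\]
In the critical case let $\ell=\infty$ and $\X=\R$. In the massive case let $\ell=\pi/\gamma$ and $\X=\R/\ell\Z$. Convolutions are taken on $\X$, and $\hat f(\omega)=\int_\X f(x)e^{2i\omega x}dx$. For $k=1,2$ define
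\[
K_k(x)=\frac{s(ik)}{2\pi i\,s(x-\frac{ik}2)s(x+\frac{ik}2)},\qquad\Theta_k(x)=\int_0^xK_k,\qquad\zz(x)=\frac{s(\frac i2+x)}{s(\frac i2-x)}=e^{-2\pi i\Theta_1(x)}.
\]
Then $\hat K_k=\sinh(p-k\omega)/\sinh p$ with $p=\pi\omega/\zeta$. This means $e^{-k|\omega|}$ when $\Delta\le-1$. Write $K=K_2$. It has the sign of $-\Delta$.

Let $y(x)=1/\cosh\pi x$, periodized in the massive case, and let $\rho=y/2$. Then $\rho+K*\rho=K_1$.

Let $e(\mu)$ be the ground state energy per site of the infinite chain at magnetization $\mu$ per site. We use the classical results of Yang and Yang \cite{YY} that
\begin{equation}\label{eq:YY}
e_0:=e(0)=-\frac\Delta4-\int_\X\rho\,\varepsilon,\quad\text{where }\varepsilon=\frac{\zz+\zz^{-1}}2-\Delta,\qquad\text{and}\qquad e(\mu)\ge e_0+c\mu^2.
\end{equation}
The inequality expresses the finiteness of the susceptibility at zero field, together with the convexity of $e$. The condensation of Bethe roots assumed in \cite{YY} is proved in \cite{Koz}.

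Let $H^o=H_{[1,n]}+\frac\Delta2(S^z_1+S^z_n)$, with free ends, and let $\Pi$ project onto the last $m$ spins being up.

\begin{proposition}\label{prop:open}
The operator $H^o$ has a unit eigenvector $\chi$ with $M$ up spins and eigenvalue $E\le ne_0+Cn^{2/3}$, such that $\|\Pi\chi\|\ge e^{-\rate m^2-o(m^2)}$.
\end{proposition}

\subsection{Reduction to an open chain}

\begin{proof}[Proof of \eqref{eq:L1}, given Proposition \ref{prop:open}]
Take $m=\lceil L/2\rceil$. For an interval $J$ and $x\in J$, let $h_x$ be the total magnetization of the sites of $J$ up to $x$. Tiling the line with copies of a state on an interval, and using \eqref{eq:YY}, gives
\begin{equation}\label{eq:height}
H_J\ge|J|e_0+c\,h_x^2/|J|-C\qquad(x\in J).
\end{equation}
The ground state energy of $H_N$ is $E_N=Ne_0+O(1)$. The lower bound is \eqref{eq:height}. The upper bound follows by restricting the ground state of a much longer ring to $N$ sites.

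\emph{Step 1: replacing $\chi$ by one configuration.}
Let $\mathbf P$ project onto the configurations of $[1,n]$ with $\sum_x|h_x|\le n^{1.9}$, and let $\mathbf P^\perp=1-\mathbf P$. Averaging \eqref{eq:height} over $x$ shows that
\[
A:=\mathbf P^\perp(H^o-E)\mathbf P^\perp\ge cn^{0.8}\,\mathbf P^\perp.
\]
The eigenvalue equation gives
\[
\chi=\mathbf P\chi-\int_0^\infty e^{-tA}\,\mathbf P^\perp H^o\mathbf P\chi\,dt .
\]
The part of the integral with $t>m^2n^{-3/4}$ has norm at most $\exp(-cm^2n^{0.05})$, which is negligible. For smaller $t$,
\[
0\preceq e^{-tA}\mathbf P^\perp\preceq e^{-t(H^o-E)}\preceq e^{o(m^2)}e^{-t(H_{[1,n]}-ne_0)}.
\]
There are only $2^n=e^{o(m^2)}$ configurations. So there is a time $t\le m^2n^{-3/4}$ and a configuration $\eta$, with $M$ up spins and $\sum_x|h_x|\le n^{1.9}+1$, such that
\begin{equation}\label{eq:oneconf}
\big\|\Pi\,e^{-t(H_{[1,n]}-ne_0)}\Psi(\eta)\big\|\ge e^{-\rate m^2-o(m^2)}.
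\end{equation}

\emph{Step 2: inserting it in the ring.}
Let $J\subset\T_N$ be the union of consecutive intervals $J_1,J_2,J_3$ of lengths $n$, $n$ and $\lceil10n^{2/3}\rceil$. Put $H'=H_{J^c}-|J^c|e_0$. We have
\[
H_N-E_N=(H_J-|J|e_0)+H'+O(1),
\]
and both operators on the right are at least $-C$. So both have expectation at most $C$ in $\psi_N$.

Decompose $\psi_N=\sum_\xi\Psi(\xi)\otimes\phi_\xi$ according to the configuration $\xi$ on $J$. By \eqref{eq:height} and Markov's inequality, there is a $\xi$ of magnetization $O(\sqrt n)$ with
\[
\|\phi_\xi\|^2\ge2^{-|J|-1},\qquad\sum_x|h_x(\xi)|\le Cn^{3/2},\qquad\langle\phi_\xi,H'\phi_\xi\rangle\le C\|\phi_\xi\|^2.
\]
Let $\xi'$ equal $\eta$ on $J_1$ and the mirror image of $\eta$ on $J_2$. Choose it on $J_3$ so that its magnetization equals that of $\xi$. Then $\xi$ and $\xi'$ are joined by $\sum_x|h_x(\xi)-h_x(\xi')|\le Cn^{1.9}$ exchanges. By Lemma \ref{lem:comp},
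\[
\psi_N=e^{-(H_N-E_N)}\psi_N\succeq e^{-o(m^2)}\,\Psi(\xi')\otimes e^{-H'}\phi_\xi .
\]
Apply $e^{-t(H_N-E_N)}$, and delete the $O(n^{2/3})$ edges which are not inside $J_1$, $J_2$ or $J^c$. This costs another factor $e^{-o(m^2)}$. By Jensen's inequality, $\|e^{-(t+1)H'}\phi_\xi\|\ge e^{-C(t+1)}\|\phi_\xi\|$.

The blocks in $J_1$ and $J_2$ together form an interval of length $2m\ge L$. Using \eqref{eq:oneconf} twice, we obtain $P_N(L)^{1/2}\ge e^{-2\rate m^2-o(m^2)}$. This is \eqref{eq:L1}.
\end{proof}

\subsection{The Bethe roots}

Given real $\lambda_1,\dots,\lambda_M$, put $k_x(x')=\Theta_2(x+x')+\Theta_2(x-x')$ and define
\begin{gather*}
Z(x)=(2n+2)\Theta_1(x)+\Theta_2(2x)-\sum_jk_x(\lambda_j),\qquad Z_0(x)=(n+1)\int_0^xy,\\
G_{kj}=Z'(\lambda_k)\delta_{kj}+K(\lambda_k-\lambda_j)-K(\lambda_k+\lambda_j),\qquad\mathcal N(x)=\#\{j:|\lambda_j|\le x\}.
\end{gather*}
Note that $Z_0(\ell/2)=M+r$. The equation for $\rho$ gives
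\begin{equation}\label{eq:ZZ0}
Z(x)-Z_0(x)=\Theta_2(2x)-\int_0^{\ell/2}k_x\,d(\mathcal N-Z_0).
\end{equation}

\begin{lemma}\label{lem:roots}
For large $n$ there are $\lambda_k\in(0,\min(\ell/2,C\log n))$ such that $Z(\lambda_k)=k$ for $1\le k\le M$, and
\[
|\mathcal N-Z_0|\le Cr\ \text{ on }[0,\ell/2),\qquad G\ge n^{-C}.
\]
\end{lemma}

\begin{proof}
\emph{Existence in the critical case.} We use a fixed point argument, in the spirit of \cite{DKKMT}. For $t$ in the cube $|t_j-j|\le r-\sqrt n$, put $\lambda_j=Z_0^{-1}(t_j)$. Then
\[
|\mathcal N-Z_0|\le r,\qquad|\lambda_j|\le C\log n,\qquad Z_0'(\lambda_j)\ge c\sqrt n.
\]
The function $k_x$ has constant sign and decreasing modulus on $\R_+$. Integration by parts in \eqref{eq:ZZ0} therefore gives $|Z-Z_0|\le1+2r|\Theta_2|$. At the points $\lambda_j$ we have $2|\Theta_2|\le1-c/\log n$. So $t_j\mapsto j-(Z-Z_0)(\lambda_j)$ maps the cube into itself. Brouwer's theorem gives a solution.

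\emph{Existence in the massive case.} For any $\lambda$ we have $Z(0)=0$ and $Z(\ell/2)=M+2r+1$. The Poincar\'e--Miranda theorem gives a solution in $(0,\ell/2)^M$.

\emph{The matrix $G$ for $\Delta\ge0$.} Here $K\le0$, so $Z>0$ on $\R_+$ and the roots are positive. Also
\[
G_{kk}-\sum_{j\ne k}|G_{kj}|\ge(2n+2)K_1(\lambda_k)\ge n^{-C}.
\]

\emph{The matrix $G$ for $\Delta<0$.} Here $\hat K\ge0$. So it suffices to show that $Z'\ge1$ on the interval $J=[-\max|\lambda_j|,\max|\lambda_j|]$. This also shows that the roots are positive.

Define $R$ by $\hat R=\hat K/(1+\hat K)=\hat\rho\hat K_2/\hat K_1$. The ratio $\hat K_2/\hat K_1$ is the transform of a positive function. That function has mass less than $1$ if $\Delta>-1$, and it equals $K_1$ otherwise. So $R\ge0$, $R$ has bounded variation, and $\int R\le\frac12$. With $\nu=\sum_j(\delta_{\lambda_j}+\delta_{-\lambda_j})$,
\begin{equation}\label{eq:res}
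Z'=Z_0'-R*(\nu-Z')+O(1).
\end{equation}
Between consecutive atoms of $\nu$ the integral of $|Z'|$ is at least $1$. Hence $R*\nu\le C+R*(|Z'|1_J)$. Let $z$ be the supremum of the negative part of $Z'$. Then
\[
Z'\ge Z_0'-C-\theta z,\qquad\theta=\sup R*(1+1_J)\le1.
\]
In the critical case $\theta\le1-c/\log n$; for $\Delta=-1$ this uses $K_1(x)\asymp x^{-2}$ at infinity. Thus $z\le C\log n$, and $Z'\ge c\sqrt n$ on $J$.

In the massive case $Z_0'\ge cn$. This forces $z=0$ and $Z'\ge cn$. Then $|\mathcal N-Z|\le2r+1$, and \eqref{eq:res} gives $|Z'-Z_0'|\le Cr$. So $|\mathcal N-Z_0|\le Cr$ in this case too.
\end{proof}

Fix these roots. Since $|Z'|\le Cn$, they are at distance at least $c/n$ from each other, from $0$ and from $\ell/2$. Integrating by parts in \eqref{eq:ZZ0}, we find a constant $t_0>0$ such that
\begin{equation}\label{eq:strip}
|Z-Z_0|\le Cr\ \text{ on }[0,\ell/2),\qquad|Z'-Z_0'|\le Cr\ \text{ on }\{|\Im x|\le t_0\}.
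\end{equation}

\subsection{Overlaps of Bethe vectors}

Let $w(x)=s(x)^2$, so that $w(x)-w(x')=s(x-x')s(x+x')$. Put $w_j=w(\lambda_j)$ and $w_*=w(i/2)$. For $u=(u_1,\dots,u_M)$, and up spins at $x_1<\dots<x_M$, define
\[
\chi_u(x_1,\dots,x_M)=\sum_{\varpi,\epsilon}\ \prod_j\epsilon_j\zz(v_j)^{x_j}\prod_{j<k}\frac{w(v_k-i)-w(v_j)}{w(v_k)-w(v_j)},\qquad v_j=\epsilon_ju_{\varpi(j)}.
\]
The sum is over permutations $\varpi$ and signs $\epsilon_j$. Let
\[
D(u)=\prod_{j<k}|w(u_k)-w(u_j)|,\qquad W(u)=\prod_{j<k}|w(u_k-i)-w(u_j)|.
\]
For real $u$, every term of $\chi_u$ has modulus $W(u)/D(u)$. So for any number of up spins on at most $n$ sites,
\begin{equation}\label{eq:crude}
\|\chi_u\|\le e^{Cn\log n}\,W(u)/D(u).
\end{equation}

Put $Q(x)=\prod_j(w(x)-w_j)$ and $Q_k(x)=Q(x)/(w(x)-w_k)$, and define
\[
Y_k(x)=\zz(x)^{n+1}Q_k(x-i)-\zz(x)^{-n-1}Q_k(x+i).
\]
The conditions $Z(\lambda_k)\in\Z$ are the Bethe equations $Y_k(\lambda_k)=0$. They imply \cite{ABBBQ} that $H^o\chi_\lambda=E\chi_\lambda$, where
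\begin{equation}\label{eq:energy}
E=-\frac{\Delta n}4-\sum_j\varepsilon(\lambda_j)+O(1)=ne_0+O(r).
\end{equation}
The second equality uses Lemma \ref{lem:roots} and \eqref{eq:YY}.

We use the Slavnov formula for the open chain, due to Wang \cite{Wang} for $\Delta=-1$ and to Kitanine et al.\ \cite[\S4.2]{KKMNST} otherwise. For a solution $\lambda$ of the Bethe equations with distinct positive entries, and arbitrary $u$, it states that
\begin{equation}\label{eq:slavnov}
\Big|\sum_x\chi_u(x)\chi_\lambda(x)\Big|=\frac{|\det(\Gamma_j(u_l))_{l,j}|}{D(u)D(\lambda)},\qquad
\Gamma_j(x)=\frac{s(2\lambda_j)}{s(i)}\,\frac{w(x)-w_*}{w(x)-w_j}\,Y_j(x).
\end{equation}
In the notation of \cite{KKMNST} this is the case $\xi_\pm=\eta$, written in coordinates by means of their Proposition 3.4. For $M=1$ it is the Christoffel--Darboux formula, which fixes the one-particle factors.

For an odd function $f$, define the row vectors
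\[
\mathsf v(f)=\big((f+K*f)(\lambda_j)\big)_{j\le M},\qquad X(f)=\mathsf v(f)G^{-1}.
\]
Let $\rho_k=\rho^{(2k+1)}/(2k+1)!$. Then $\mathsf v(\rho_k)_j=K_1^{(2k+1)}(\lambda_j)/(2k+1)!$.

\begin{lemma}\label{lem:overlap}
For $S\subset\{1,\dots,M\}$ with $|S|=m$, put $\mathcal W(S)=W(\lambda_S)^{-1}\prod_{a\in S}|s(\lambda_a+\frac i2)|^{2m}$. Then
\[
\|\Pi\chi_\lambda\|\ge e^{-Cn\log n}\,\frac{W(\lambda)}{D(\lambda)}\,\mathcal W(S)\,\big|\det(X(\rho_k)_a)_{0\le k<m,\ a\in S}\big|.
\]
\end{lemma}

\begin{proof}
For $l=0,1,\dots,m-1$ in turn, multiply \eqref{eq:slavnov} by $|\zz(u_{M-l})|^{-(n-l)}$ and let $u_{M-l}\to i/2$. The function $\zz$ has a pole at $i/2$, and $w(-i/2)=w(i/2)$. So each limit puts the last free up spin at the last free site, and leaves the Bethe vector of the remaining parameters. The left side becomes the overlap of $\chi_\lambda$ with $\chi_\mu\otimes{\uparrow}^m$, where $\mu=(u_1,\dots,u_{M-m})$.

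On the right side we use the identity $s(2x')/(w(x)-w(x'))=\frac{s'}s(x-x')-\frac{s'}s(x+x')$. For $x=\frac i2+\delta$ it gives
\[
\Gamma_j(x)=\frac{2\pi i\,(w(x)-w_*)}{s(i)^2s(2\delta)}\,\zz(x)^{n+1}Q(x-i)\big[K_1(\lambda_j-\delta)-K_1(\lambda_j+\delta)\big]+O(\delta^{n+2}).
\]
The bracket equals $-2\sum_k\delta^{2k+1}\mathsf v(\rho_k)_j$. In step $l$ the rows $\mathsf v(\rho_k)$ with $k<l$ are already present, and $D(u)$ contains a factor $|w(x)-w_*|^l\sim|s(i)\delta|^l$. Also $|\zz(x)\delta|\to|s(i)|$. So step $l$ produces the row $\mathsf v(\rho_l)$ and a factor $2\pi|Q(i/2)|$. The modulus of the overlap is therefore
\[
\frac{(2\pi|Q(i/2)|)^m}{D(\lambda)D(\mu)\prod_l|w(\mu_l)-w_*|^m}\,\big|\det\big(\mathsf v(\rho_0),\dots,\mathsf v(\rho_{m-1}),\Gamma(\mu_1),\dots,\Gamma(\mu_{M-m})\big)\big|.
\]

Now take $\mu=(\lambda_k)_{k\notin S}$. The Bethe equations and the same identity give
\[
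\Gamma_j(\lambda_k)=-2\pi i\,\frac{w_k-w_*}{s(i)}\,\zz(\lambda_k)^{n+1}Q_k(\lambda_k-i)\,G_{kj}.
\]
The determinant with rows $\mathsf v(\rho_0),\dots,\mathsf v(\rho_{m-1})$ and $(G_{k\cdot})_{k\notin S}$ is $\pm\det G$ times the minor in the statement. Moreover
\[
\det G\ge n^{-Cn},\qquad w_k-w_*=|s(\lambda_k+\tfrac i2)|^2\ge c,\qquad\prod_{k\notin S}|Q_k(\lambda_k-i)|=\frac{W(\lambda)W(\mu)}{W(\lambda_S)}.
\]
The lemma follows from the Cauchy--Schwarz inequality and \eqref{eq:crude} for $\chi_\mu$.
\end{proof}

\subsection{A lower bound on the determinant}

Let $y_+=y(0)$ and $y_-=y(\ell/2)$; in the critical case these are $1$ and $0$. Let $\sigma$ be the probability density $\cosh(\pi x/2)/(\sqrt2\cosh\pi x)$, periodized in the massive case. We show in the Appendix that
\begin{equation}\label{eq:ode}
y'^2=\pi^2(y_+^2-y^2)(y^2-y_-^2),\qquad4\sigma^2=(y+y_+)(y+y_-).
\end{equation}
Thus $y$ maps $\sigma\,dx$ to the arcsine law on $[y_-,y_+]$. Also
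\begin{equation}\label{eq:tri}
\rho_k=\tfrac12y'\big((-1)^k\pi^{2k}y^{2k}+\text{lower even powers of }y\big).
\end{equation}
Let $\mathcal F$ be the span of $\rho_0,\dots,\rho_{m-1}$. We will show that $X(f)_a$ is very close to $f(\lambda_a)/Z'(\lambda_a)$ for most elements $f$ of a Lagrange basis of $\mathcal F$. A crude bound handles the others.

Put $r_0=m^2/n$, which is much larger than $r$. For a large constant $A$, choose $x_*$ with
\[
Z(x_*)\in\tfrac12+\Z,\qquad Z_0(\ell/2)-Z_0(x_*)=(A+o(1))r_0.
\]
Then $y(x_*)\asymp A(m/n)^2$ in the critical case, and $\ell/2-x_*\asymp A(m/n)^2$ in the massive case. Let $\mathcal R$ be the rectangle $|\Re x|\le x_*$, $|\Im x|\le t_0$, where we may assume $t_0\le\frac14$. By \eqref{eq:strip},
\begin{equation}\label{eq:rect}
\Re Z'\asymp|Z'|\asymp n\,y(\Re x)\quad\text{on }\mathcal R.
\end{equation}
By \eqref{eq:strip} again, $Z>Z(x_*)$ on $(x_*,\ell/2)$. So the points of $\mathcal R$ at which $Z$ is an integer are exactly $0$ and the $\pm\lambda_a$ with $\lambda_a<x_*$.

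\begin{lemma}\label{lem:quad}
For $f\in\mathcal F$,
\[
X(f)_a=1_{\{\lambda_a<x_*\}}\frac{f(\lambda_a)}{Z'(\lambda_a)}+O(n^C\mathcal E(f)),
\]
where
\[
\mathcal E(f)=\sup_{x_*\le x<\ell/2}|f(x)|+\sup_{x+it\in\partial\mathcal R}|f(x+it)|\,e^{-cny(x)|t|}.
\]
\end{lemma}

\begin{proof}
Let $g(x)=K(\lambda_j-x)f(x)$. The sum of $g/Z'$ over the points of $\mathcal R$ where $Z\in\Z$ equals $\oint_{\partial\mathcal R}g/(e^{2\pi iZ}-1)$. It differs from $\int_{-x_*}^{x_*}g$ by integrals of $g\,e^{\pm2\pi iZ}/(1-e^{\pm2\pi iZ})$ over the upper and lower halves of $\partial\mathcal R$.

By \eqref{eq:rect} and the choice of $x_*$, the denominators are bounded below, and $|e^{\pm2\pi iZ}|\le e^{-cny(x)|t|}$. Since $f$ is odd, we obtain
\[
\mathsf v(f)_j=\sum_{a:\,\lambda_a<x_*}\frac{f(\lambda_a)}{Z'(\lambda_a)}G_{aj}+O(\mathcal E(f)).
\]
Multiply by $G^{-1}$.
\end{proof}

\begin{lemma}\label{lem:sing}
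For $f\in\mathcal F$ we have $\|X(f)\|\ge e^{-Cm\log n}\sup_\R|f|$.
\end{lemma}

\begin{proof}
Write $f=\sum_{k<m}c_k\rho_k$ and $\phi=f+K*f$. Cauchy's estimates give $\sup_\R|f|\le C^m\max|c_k|$.

The function $K_1$ is a multiple of $1/(w-w_*)$. Therefore $\phi=s(2x)q(w)/(w-w_*)^{2m}$, for a polynomial $q$ of degree less than $2m$. Up to a constant factor, the $c_k$ are Laurent coefficients of $\phi$ at $i/2$.

The numbers $w_j$ are at most $n^C$ and are separated by $n^{-C}$, and $s(2\lambda_j)\ge c/n$. Interpolating $q$ at $2m$ of them gives $\max|c_k|\le e^{Cm\log n}\|\mathsf v(f)\|$. Finally, $\|\mathsf v(f)\|\le Cn\|X(f)\|$.
\end{proof}

We now choose the roots to remove. We have $\sigma\le C\sqrt y$. So if $A$ is large, then $Z'\ge4m\sigma$ on $[0,x_*]$, while $m\int_{x_*}^{\ell/2}\sigma\le Cr_0$. Divide $(0,x_*)$ into $m$ intervals of equal $\sigma$-measure. Each contains a root. Pick one from each interval, and let $S$ be the set of their indices. For any function $\phi$ of bounded variation,
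\begin{equation}\label{eq:disc}
\Big|\sum_{a\in S}\phi(\lambda_a)-2m\int_0^{\ell/2}\phi\,\sigma\Big|\le Cr_0\operatorname{Var}\phi .
\end{equation}
Write $y_a=y(\lambda_a)$.

\begin{proposition}\label{prop:det}
There is a set $S'$ of $m$ indices, with $|S'\setminus S|\le m^{0.999}$, such that
\[
\big|\det(X(\rho_k)_a)_{0\le k<m,\ a\in S'}\big|\ge e^{-o(m^2)}\,\pi^{m^2}\prod_{a<b\text{ in }S}|y_a^2-y_b^2|.
\]
\end{proposition}

\begin{proof}
For $b\in S$ let
\[
f_b=Z'(\lambda_b)\,\frac{y'}{y'(\lambda_b)}\prod_{a\in S\setminus\{b\}}\frac{y^2-y_a^2}{y_b^2-y_a^2}\in\mathcal F.
\]
By \eqref{eq:tri}, the change of basis from $(f_b)$ to $(\rho_k)$ has determinant $e^{O(m\log n)}\pi^{m^2}\prod|y_a^2-y_b^2|$ in modulus. So we need to find $S'$ with $|\det(X(f_b)_a)_{b\in S,\,a\in S'}|\ge e^{-o(m^2)}$.

\emph{Step 1: the size of $f_b$.}
The numbers $y_a^2$ are separated by $n^{-C}$. Apply \eqref{eq:disc} to $\log\max(|Y^2-y^2|,n^{-C})$, whose variation is $O(\log n)$. For bounded complex $Y$ this gives
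\begin{equation}\label{eq:pot}
\sum_{a\in S\setminus\{b\}}\log|Y^2-y_a^2|\le m\int_\X\log|Y^2-y^2|\,\sigma+Cr_0\log n.
\end{equation}
When $Y=y_b$, the two sides differ by $O(r_0\log n)$.

Let $g$ be the Green function of the complement of $[y_-,y_+]$, with pole at infinity. Up to an additive constant, the integral in \eqref{eq:pot} equals
\[
U(Y)=g(Y)+g(-Y)-g(-y_-).
\]
Hence, for $|\Im x|\le t_0$,
\[
|f_b(x)|\le\exp\big(mU(y(x))-mU(y_b)+Cr_0\log n\big).
\]
In the critical case $U(y(x+it))\le C\sqrt{y(x)}$. Here $Cm\sqrt y-cny\le Cr_0$ for every $y$, and $m\sqrt{y(x)}\le Cr_0$ for $|x|\ge x_*$. In the massive case $U(y(x+it))\le C(|t|+\ell/2-|x|)$, and $y\ge c$. In both cases it follows that
\[
\mathcal E(f_b)\le\exp\big(-mU(y_b)+Cr_0\log n\big).
\]

\emph{Step 2: the good rows.}
Call $b$ \emph{good} if $mU(y_b)\ge r_0\log^2n$. On $[y_-,y_+]$ we have $U(y)\ge c(y-y_-)$. So the arcsine law gives mass at most $C\sqrt v$ to $\{U\le v\}$. By \eqref{eq:disc}, the number of indices that are not good is at most $Cm\sqrt{m/n}\log n\le m^{0.999}$.

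For good $b$ and all $a\in S$, Lemma \ref{lem:quad} gives $X(f_b)_a=\delta_{ab}+O(n^{-2})$. So the minor on the good rows and the good columns is at least $\frac12$ in modulus.

\emph{Step 3: the other rows.}
Add them one at a time. Given a new row $b$, subtract from $f_b$ a combination of the earlier $f_{b'}$, so that the resulting $X(f)$ vanishes in the columns already chosen. We still have $f(\lambda_b)=Z'(\lambda_b)\ge1$. By Lemma \ref{lem:sing}, $X(f)$ has an entry of modulus at least $e^{-Cm\log n}$, necessarily in a new column. Adding that column multiplies the minor by this entry, up to sign. The total loss is $\exp(-Cm^{1.999}\log n)$.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{prop:open}}

Each factor $|s(\cdot)|$ in $\mathcal W$ lies between $c$ and $n^C$. Exchanging one index therefore changes $\mathcal W$ by a factor at most $e^{Cm\log n}$, and $\mathcal W(S')\ge e^{-o(m^2)}\mathcal W(S)$.

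Apply Lemma \ref{lem:overlap} to $S'$, together with Proposition \ref{prop:det} and \eqref{eq:crude}. We find that $\chi_\lambda\ne0$, and that $\chi=\chi_\lambda/\|\chi_\lambda\|$ satisfies
\[
\|\Pi\chi\|\ge e^{-o(m^2)}\,\pi^{m^2}\,\mathcal W(S)\prod_{a<b\text{ in }S}|y_a^2-y_b^2|=e^{m^2\mathcal S+o(m^2)}.
\]
The equality follows from \eqref{eq:disc} and \eqref{eq:pot}, with
\begin{multline}\label{eq:S}
\mathcal S=\log\pi+\frac12\iint\log|y(x)^2-y(x')^2|\,\sigma(x)\sigma(x')\,dx\,dx'\\
+2\int\log|s(x+\tfrac i2)|\,\sigma(x)\,dx-\iint\log|s(x-x'+i)|\,\sigma(x)\sigma(x')\,dx\,dx'.
\end{multline}
The integrals are over $\X$. We show in the Appendix that $\mathcal S=-\rate$. The bound on the eigenvalue is \eqref{eq:energy}. This proves Proposition \ref{prop:open}, and with it Theorem \ref{thm:1}.\qed

\appendix
\section{Appendix}

\subsection{The identities \eqref{eq:ode}}

In the critical case these are elementary. In the massive case $y$ is an even elliptic function of order two, with periods $\ell$ and $2i$. Its poles are at $\pm i/2$, and $y(x+i)=-y(x)$.

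The functions $y'^2$ and $\sigma^2$ are even and elliptic, with the same periods and with poles only at $\pm i/2$. So they are polynomials in $y$, of degrees $4$ and $2$. The leading coefficients are read off at the pole $i/2$. The roots are found from the zeros of $y'$ at the half periods, and from the zeros of $\sigma$ at $i$ and $i+\ell/2$. The latter are forced by evenness and $\sigma(x+2i)=-\sigma(x)$.

\subsection{The value of $\mathcal S$}

We have $\hat\sigma=\cosh\omega/\cosh2\omega$. For a function $f$, write
\[
\mathcal I_u(f)=\iint\log|f(x-x'+iu)|\,\sigma(x)\sigma(x')\,dx\,dx'-2\int\log|f(x+\tfrac i2)|\,\sigma(x)\,dx.
\]
In the critical case let $\vartheta(x)=\sinh(\pi x)/\pi$, and set $\gamma=0$. In the massive case let
\[
\vartheta(x)=s(x)\prod_{k\ge1}\frac{(1-e^{-2k\gamma+2i\gamma x})(1-e^{-2k\gamma-2i\gamma x})}{(1-e^{-2k\gamma})^2}.
\]
In both cases, for real $x$ and $x'$,
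\[
|y(x)^2-y(x')^2|=\frac{e^\gamma}{\pi^2}\,\frac{|\vartheta(x-x')\vartheta(x+x')|}{|\vartheta(x+\frac i2)\vartheta(x'+\frac i2)|^2}.
\]
In the massive case this is the factorization of a difference of two values of $\wp$. It uses $y^2=-\pi^{-2}\wp(x-\frac i2)+\text{const}$ and $|\vartheta(x+i)|=e^\gamma|\vartheta(x)|$. Consequently
\[
\mathcal S=\tfrac\gamma2+\mathcal I_0(\vartheta)-\mathcal I_1(s).
\]

\emph{The critical case.} For $0\le u\le1$ and $\delta>0$,
\begin{equation}\label{eq:logs}
\log\frac{|s(x+iu)|}{s(\delta)}=\int_0^\infty\frac{\cos(2\delta\omega)\cosh p-\cos(2x\omega)\cosh(p-2u\omega)}{\sinh p}\,\frac{d\omega}\omega .
\end{equation}
The same formula holds for $\vartheta$, with $p=\omega$. Letting $\delta\to0$, we obtain $\mathcal S=-\int_0^\infty\mathcal B(\omega)\,d\omega/\omega$, where
\begin{align*}
\mathcal B&=\hat\sigma^2\Big(\coth\omega-\frac{\cosh(p-2\omega)}{\sinh p}\Big)-2\hat\sigma\Big(\frac1{\sinh\omega}-\frac{\cosh(p-\omega)}{\sinh p}\Big)+\coth\omega-\coth p\\
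&=\frac{\hat K_1}{\sinh\omega}\big(\hat\sigma^2\cosh2\omega-2\hat\sigma\cosh\omega+1\big)=\frac{\hat K_1\sinh\omega}{\cosh2\omega}.
\end{align*}
On the other hand, \eqref{eq:logs} gives
\[
\log\left|\frac{s(x+i)}{s(x)}\right|=2\int_0^\infty\hat K_1\sinh\omega\,\cos(2x\omega)\,\frac{d\omega}\omega,
\]
and $\int_\R\cos(2x\omega)\,dx/\cosh(\pi x/2)=2/\cosh2\omega$. Hence $\rate=\int_0^\infty\mathcal B\,d\omega/\omega=-\mathcal S$.

\emph{The massive case.} We use instead the series
\begin{align*}
\log|s(x+iu)|&=\gamma u-\log2\gamma-\sum_{k\ge1}\frac{e^{-2k\gamma u}\cos2k\gamma x}k,\\
\log\left|\frac{\vartheta(x+iu)}{s(x+iu)}\right|&=-\sum_{k\ge1}\frac2k\,\frac{\cosh(2k\gamma u)\cos(2k\gamma x)-1}{e^{2k\gamma}-1}.
\end{align*}
They give $\mathcal I_0(\vartheta)-\mathcal I_1(s)=-\gamma-\sum_k\mathcal B(k\gamma)/k$, where $\mathcal B$ is taken at $p=\infty$. Inserting the first series in \eqref{eq:rate} gives $\rate=\frac\gamma2+\sum_k\mathcal B(k\gamma)/k$. So again $\mathcal S=-\rate$.

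These two expressions for $\rate$ are the formulas \eqref{eq:rate2}.

\end{document}
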